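\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rk}{\operatorname{rk}}

\title{Teichm\"uller space is not linearly convex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32G15; Secondary 32F17, 32F45, 30F60}
\keywords{Teichm\"uller space, linear convexity, $\C$-convexity, Kobayashi metric}

\begin{document}

\begin{abstract}
We study supporting complex hyperplanes of domains biholomorphic to a Teichm\"uller space of dimension at least two. We prove that each such domain has a boundary point through which every complex hyperplane meets the domain. Thus Teichm\"uller space has no linearly convex realization, and in particular no $\C$-convex one. Neither boundedness nor boundary regularity is assumed. We also obtain versions for exhaustions and for neighborhoods of peak points.
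\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\T=\T_{g,m}$ be the Teichm\"uller space of a surface of genus $g$ with $m$ punctures, and let $n=3g-3+m$ be its dimension. A domain $\Omega\subset\C^n$ is \emph{weakly linearly convex} if each of its boundary points lies on a complex affine hyperplane disjoint from $\Omega$. Our aim is the following theorem.

\begin{theorem}[No linearly convex realization]\label{thm:main}
If $n\ge2$, then $\T$ is not biholomorphic to a weakly linearly convex domain in $\C^n$.
\end{theorem}

A domain is \emph{linearly convex} if its complement is a union of complex hyperplanes. It is \emph{$\C$-convex} if its nonempty intersections with complex lines are connected and simply connected. One has
\[
\text{convex}\Rightarrow\C\text{-convex}\Rightarrow\text{linearly convex}\Rightarrow\text{weakly linearly convex}
\]
(cf.\ \cite[Chapter 2]{APS}), so the theorem excludes all four classes. The assumption on $n$ is necessary, since $\T$ is a disk when $n=1$.

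\subsection{}
The problem of convex realizations of $\T$ belongs to uniformization theory in several variables (cf.\ \cite{Frankel}, \cite{SiuU}). K.-T.~Kim \cite{Kim} showed that the Bers embedding is not convex. V.~Markovic \cite{Markovic}, and D.~Gekhtman and Markovic \cite{GM}, excluded all bounded convex realizations. They proved that the Carath\'eodory and Kobayashi metrics of $\T$ differ, whereas these metrics agree on convex domains by Lempert's theorem \cite{Lempert}. After the works \cite{GS}, \cite{PW} and \cite{LPW}, L.~Kuai, J.~Liu, X.~Pu and L.~Wang \cite{KLPW} recently showed that a bounded realization has no locally convex boundary point.

These results concern real supporting hyperplanes, and they leave open the problem for complex ones. The two problems are different: there are $\C$-convex domains not biholomorphic to any convex domain \cite{NPZ1}. Lempert's theorem extends to bounded $\C$-convex domains with sufficiently regular boundary (cf.\ \cite{Jacquet}, \cite{Edigarian}), but it fails for linearly convex domains, for instance for the product of an annulus and a disk. Our proof makes no use of the Carath\'eodory metric.

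\subsection{}
Let us outline the argument. We first prove a distortion theorem of Koebe type, which makes affine rescaling available. Affine rescaling is due to S.~Frankel \cite{Frankel} in the convex case; for the $\C$-convex case see \cite{NPZ2} and \cite{Zimmer}. Pinching a curve and rescaling, we pass from a realization of $\T$ to a realization of a Teichm\"uller space of dimension $n-1$. Here we show that the fibers of a product are mapped into affine subspaces, as in the work of Suffridge \cite{Suffridge} and Mok--Tsai \cite{MT} on convex maps. This reduces the theorem to $\T_{0,5}$.

In $\T_{0,5}$ we rescale along two commuting Dehn twists. We obtain a realization which contains a product of two half-planes, so that all its supporting lines have real directions. The rigidity of holomorphic disks in Teichm\"uller space (\cite{Tanigawa}, \cite{Miyachi}) prevents these lines from being locally parallel. The same rigidity was used against cylindrical pieces of convex boundaries in \cite{LPW}. Finally, under real translations, lines which are not parallel drift relative to one another. In the limit they cut out a tube domain, which has too many automorphisms.

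\subsection{}
The distortion theorem is given in \S\ref{sec:dist}, and Theorem \ref{thm:main} is proved in \S\ref{sec:proof}. In \S\ref{sec:local} we deduce that the obstruction is carried by a compact subset of $\T$, and that it appears near every peak point of a bounded realization. We do not treat the local problem at other boundary points, so the theorem of \cite{KLPW} is not a special case of ours.

\section{Notation}

Hyperplanes and lines are complex and affine unless stated otherwise. We write $\D$ for the unit disk and $\B(r)$ for the ball $\{|z|<r\}$ in $\C^n$. We put $\HH_c=\{\im\tau>c\}\subset\C$ and $\HH=\HH_0$.

\subsection{Teichm\"uller space}
For the basic theory we refer to \cite{Hubbard}. The space $\T$ is a contractible Stein manifold, and $\T_{1,2}$ is biholomorphic to $\T_{0,5}$. The Teichm\"uller distance $d_T$ is proper, and it is the integrated form of the Kobayashi metric $\kappa$ of $\T$. For $n\ge2$, the group of holomorphic automorphisms of $\T$ is countable (cf.\ \cite{Royden}, \cite{EK}).

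\subsubsection{The Bers embedding}
The Bers embedding centered at $x$ lies between two balls of a normed space whose radii have ratio $3$. After a linear change of coordinates, it is an injective holomorphic map $\beta_x\colon\T\to\C^n$ with
\[
\beta_x(x)=0,\qquad \B(1)\subset\beta_x(\T)\subset\B(R),
\]
where $R$ depends only on $n$. The set $N_x=\beta_x^{-1}(\B(1/2))$ is simply connected. It lies between the $d_T$-balls about $x$ of radii $\epsilon_0$ and $1$, where $\epsilon_0>0$ depends only on $n$.

\subsubsection{Pinching a curve}\label{sss:pinch}
The hyperbolic lengths $\ell_\alpha$ of the simple closed curves separate the points of $\T$, and a finite sum of them is a proper function. They satisfy Wolpert's inequality \cite{Wolpert1}
\begin{equation}\label{eq:wolpert}
|\log\ell_\alpha(x)-\log\ell_\alpha(x')|\le 2d_T(x,x').
\end{equation}

Let $\gamma$ be a nonseparating curve if $g\ge1$, and a curve enclosing two punctures if $g=0$. Accordingly, let $X$ be $\T_{g-1,m+2}$ or $\T_{0,m-1}$. The quotient of $\T$ by the Dehn twist along $\gamma$ is the complement of a smooth hypersurface $X$ in a complex manifold, and a meridian of $X$ represents the twist (cf.\ \cite{EM}, \cite{HK}). Since $X$ is Stein and contractible, it has a neighborhood biholomorphic to a neighborhood of $X\times\{0\}$ in $X\times\C$ (cf.\ \cite{SiuS}).

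Write the last coordinate as $e^{i\tau}$. We obtain an injective holomorphic map $j(x,\tau)$ into $\T$, defined for $\im\tau$ large, locally uniformly in $x\in X$. As $\im\tau\to\infty$,
\begin{equation}\label{eq:pinch}
\ell_\alpha(j(x,\tau))\to\ell_\alpha(x),\qquad (\im\tau)\,\ell_\gamma(j(x,\tau))\to2\pi^2
\end{equation}
for all curves $\alpha\neq\gamma$ disjoint from $\gamma$, uniformly in $\re\tau$ and locally uniformly in $x$ (cf.\ \cite{Wolpert2}).

\subsubsection{Holomorphic disks}
We need Tanigawa's rigidity theorem \cite{Tanigawa} in the following form, which is a special case of \cite[Theorem 1.1]{Miyachi}.

\begin{theorem}[Rigidity of disks]\label{thm:disks}
Let $f_1,f_2\colon\D\to\T$ be holomorphic maps such that $d_T(f_1,f_2)$ is bounded. If $f_1(re^{i\theta})$ leaves every compact set as $r\to1$ for a set of $\theta$ of positive measure, then $f_1=f_2$.
\end{theorem}

\subsection{Univalent functions}\label{ss:univ}
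Let $u$ be univalent on $\HH$, and put $y=\im\eta$. The Koebe estimates read
\begin{equation}\label{eq:koebe}
\tfrac12y|u'(\eta)|\le\operatorname{dist}(u(\eta),\partial u(\HH))\le2y|u'(\eta)|,\qquad |u''(\eta)/u'(\eta)|\le3/y.
\end{equation}
If a segment in $u(\HH)$ ends on the boundary, its preimage ends at a single point of $\R\cup\{\infty\}$. By the Gehring--Hayman theorem, the hyperbolic geodesic with the same endpoints as this preimage has an image of length at most $K_0$ times that of the segment, where $K_0$ is an absolute constant (cf.\ \cite[Proposition 2.14, Theorem 4.20]{Pommerenke}). A univalent function on $\D$ without zeros is outer (cf.\ \cite[Theorem 3.17]{Duren}).

\section{Distortion of linearly convex embeddings}\label{sec:dist}

We call an injective holomorphic map $\varphi\colon G\to\C^n$ on a domain $G\subset\T$ \emph{admissible} if $\Omega=\varphi(G)$ is weakly linearly convex. When $G=\T$, we call it an \emph{admissible realization}. Admissibility is preserved by affine automorphisms of $\C^n$.

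\subsection{The distortion theorem}
For $z\in\Omega$, let $\LL(\Omega,z)$ be the compact set of complex affine functions $\xi$ which have no zero in $\Omega$ and satisfy $\xi(z)=1$. Put
\[
|v|_z=\max\{|d\xi(v)|:\xi\in\LL(\Omega,z)\}.
\]
The disk $\{z+\zeta v:|\zeta||v|_z<1\}$ contains no boundary point of $\Omega$, so it lies in $\Omega$. Hence
\begin{equation}\label{eq:easy}
\kappa(x;v)\le|d\varphi(v)|_{\varphi(x)},
\end{equation}
and $|\cdot|_z$ is a norm.

\begin{proposition}[Distortion]\label{prop:dist}
There is $C=C(\T)$ such that $|d\varphi(v)|_{\varphi(x)}\le C\kappa(x;v)$ for every admissible $\varphi\colon G\to\C^n$, every $x$ with $N_x\subset G$, and every tangent vector $v$ at $x$.
\end{proposition}

\begin{proof}
Choose affine coordinates with $\varphi(x)=0$ and $|v|/\sqrt n\le|v|_0\le|v|$. Then $\B(1)\subset\Omega$. The map $f=\beta_x\circ\varphi^{-1}$ takes values in $\B(R)$. Hence $\|df(0)\|\le R$ and
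\[
\kappa(x;d\varphi^{-1}(v))\ge|df(0)v|/R\ge R^{-n}|\det df(0)|\,|v|.
\]
It suffices to bound $|\det df(0)|$ from below. Suppose that $\det df_k(0)\to0$ for a sequence of data $\varphi_k,x_k,\Omega_k,f_k$. Let $V$ be the $(n+1)$-dimensional space of affine functions. We may assume that the uniformly bounded sets $\LL_k=\LL(\Omega_k,0)$ converge to a set $\LL\subset V$ in the Hausdorff metric. This set contains $1$ and spans $V$.

\emph{Step 1. There is no decomposition $V=W_1\oplus W_2$ into nonzero subspaces with $\LL\subset W_1\cup W_2$.}
Suppose there is one, with $1\in W_1$. Define $v\in\C^n$ by requiring $d\xi(v)=0$ on $W_1$ and $d\xi(v)=\xi(0)$ on $W_2$. For $\xi\in\LL$ the function $\xi(\zeta v)$ is either $1$ or $1+\zeta$, and both cases occur.

Fix $A$ so large that the circle $|1+\zeta|=1$ has Kobayashi length less than $\epsilon_0$ in the annulus $A^{-1}<|1+\zeta|<A$. For large $k$, no member of $\LL_k$ vanishes at $\zeta v$ when $\zeta$ is in the annulus. The annulus contains $0$, so $\zeta\mapsto\zeta v$ maps it into $\Omega_k$, and maps the circle into the simply connected set $\varphi_k(N_{x_k})$. But some member of $\LL_k$ has winding number one along the circle, which is impossible.

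\emph{Step 2. Choice of weights.}
Take a basis of $V$ in $\LL$, and join two of its elements if both occur in the expansion of some member of $\LL$. The resulting graph is connected by Step 1. Hence we can extend the basis to a finite family $\xi_1,\dots,\xi_N\in\LL$ which still has the property in Step 1.

For $J\subset\{1,\dots,N\}$, let $\rk J$ be the dimension of the span $W_J$ of $\{\xi_l\}_{l\in J}$. Call $I$ a \emph{base} if $\#I=\rk I=n+1$. Let $a_l$ be the proportion of the bases which contain $l$. Then $\sum a_l=n+1$.

Suppose $1\le\rk J\le n$. Each base has at most $\rk J$ elements in $J$. By the property in Step 1, the $\xi_l$ outside $W_J$ span a space of dimension greater than $n+1-\rk J$. So some base has fewer than $\rk J$ elements in $J$. Therefore there is $\theta\in(0,1)$ with
\begin{equation}\label{eq:weights}
\sum_{l\in J}a_l\le\theta\rk J\qquad\text{whenever }\rk J\le n.
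\end{equation}

\emph{Step 3. A square integrable function.}
Choose $\xi_l^k\in\LL_k$ converging to $\xi_l$. Let $\lambda_l^k$ be the linear form on $\C^{n+1}$ with $\lambda_l^k(1,z)=\xi_l^k(z)$. Since $\sum a_l=n+1$,
\begin{equation}\label{eq:int}
\int_{\C^n}\prod_l|\xi_l^k|^{-2a_l}=c_n\int_{S^{2n+1}}\prod_l|\lambda_l^k|^{-2a_l}.
\end{equation}
At a point of the sphere, put $s_l=\log(2/|\lambda_l^k|)>0$ and $J(s)=\{l:s_l>s\}$. For large $k$, the forms indexed by any base are uniformly independent. So there is a constant $s_0$ such that $\rk J(s)\le n$ for $s\ge s_0$. Selecting indices greedily in decreasing order of $s_l$, we find a base $I$ with $\#(I\cap J(s))=\rk J(s)$ for all $s$. By \eqref{eq:weights},
\[
\sum_la_ls_l=\int_0^\infty\sum_{l\in J(s)}a_l\,ds\le(n+1)s_0+\theta\sum_{l\in I}s_l .
\]
Thus the integrand on the right of \eqref{eq:int} is at most a constant times $\sum_I\prod_{l\in I}|\lambda_l^k|^{-2\theta}$, the sum being over all bases. As $\theta<1$, the integrals \eqref{eq:int} are bounded for large $k$.

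The function $F_k=\prod_l(\xi_l^k)^{-a_l}$ has a holomorphic branch on $\varphi_k(N_{x_k})$ with $F_k(0)=1$. Changing variables by $f_k$ and using the mean value inequality, we get
\[
\operatorname{vol}(\B(1/2))\,|\det df_k(0)|^{-2}\le\int_{\varphi_k(N_{x_k})}|F_k|^2=O(1),
\]
a contradiction.
\end{proof}

\subsection{Rescaling}
We say that a sequence of maps into $\C^n$ is \emph{normalized} at $p$ if their values, their differentials and the inverses of their differentials at $p$ are bounded.

\begin{proposition}[Compactness]\label{prop:cpt}
Let $D$ be a complex $n$-manifold exhausted by increasing domains $D_k\ni p$. Let $j_k\colon D_k\to\T$ be holomorphic maps with $\kappa(j_k(p);dj_k(v))\ge c|v|$ for some $c>0$. Let $\varphi_k\colon G_k\to\Omega_k$ be admissible, where $G_k$ contains the ball of radius $r_k\to\infty$ about $j_k(p)$. Suppose that $\psi_k=\varphi_k\circ j_k$ is normalized at $p$.
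\begin{enumerate}
\item A subsequence of $\psi_k$ converges locally uniformly to a map $\psi\colon D\to\C^n$, which is injective if the $j_k$ are. Along this subsequence, any limit of hyperplanes disjoint from $\Omega_k$ is disjoint from $\psi(D)$.
\item Let $Y\ni p$ be a connected complex submanifold such that $\psi(Y)$ is open in an affine subspace $L$. Suppose that $\delta(q)=\liminf_kd_T(j_k(p),j_k(q))$ tends to infinity as $q$ leaves the compact subsets of $Y$. Then each boundary point of $\psi(Y)$ in $L$ lies on a limit hyperplane as in \textup{(1)}. In particular, $\psi(Y)$ is weakly linearly convex in $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\xi\in\LL(\Omega_k,\psi_k(p))$. Proposition \ref{prop:dist} gives $|d\log(\xi\circ\varphi_k)|\le C\kappa$ on the ball of radius $r_k-1$. Integrating, and maximizing over $\xi$, we obtain
\[
|\psi_k(q)-\psi_k(p)|_{\psi_k(p)}\le1+\exp\bigl(Cd_T(j_k(p),j_k(q))\bigr).
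\]
The right side is locally uniformly bounded, since holomorphic maps decrease Kobayashi distances. By \eqref{eq:easy}, the norm on the left dominates a fixed multiple of the Euclidean norm. The assertions follow from the theorems of Montel and Hurwitz.

(2) Let $z=\lim_l\psi(q_l)$ be a boundary point, with $q_l\in Y$. Then $\delta(q_l)\to\infty$. Suppose that the ball of radius $2\epsilon$ about $z$ lies in $\Omega_k$ for infinitely many $k$. Choose $l_0$ with $|\psi(q_l)-z|<\epsilon$ for $l\ge l_0$. The Kobayashi distance of this ball gives
\[
\delta(q_l)\le\limsup_kd_T(j_k(p),j_k(q_{l_0}))+2\qquad(l\ge l_0),
\]
which is absurd. Hence each ball about $z$ meets $\partial\Omega_k$ for large $k$, and $z$ lies on a limit hyperplane. This hyperplane misses $\psi(Y)$, so it cuts $L$ in a hyperplane of $L$.
\end{proof}

Take $D=Y=\T$ and $j_k=\mathrm{id}$. We see that \emph{a normalized sequence of admissible maps whose domains exhaust $\T$ subconverges to an admissible realization}. It follows that such a sequence is normalized at all points, uniformly on compact sets. So the point of normalization may also be allowed to vary in a compact set.

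For a local biholomorphism $\psi$ into $\C^n$, written in coordinates, define holomorphic functions $\Gamma^\lambda_{\mu\nu}$ by
\[
\partial_\mu\partial_\nu\psi=\sum_\lambda\Gamma^\lambda_{\mu\nu}\,\partial_\lambda\psi .
\]
They do not change when $\psi$ is followed by an affine automorphism. Applying Proposition \ref{prop:cpt}\,(1) on the unit polydisk and scaling the variables, we obtain the following.

\begin{corollary}\label{cor:gamma}
Let $j$ be a holomorphic map into $\T$ from a polydisk with center $p$ and radii $r_1,\dots,r_n$. Suppose that $\kappa(j(p);dj(v))\ge c\max_\mu|v_\mu|/r_\mu$. Then, for every admissible realization $\varphi$, the map $\varphi\circ j$ satisfies
\[
|\Gamma^\lambda_{\mu\nu}(p)|\le C\,\frac{r_\lambda}{r_\mu r_\nu},
\]
where $C$ depends only on $\T$ and $c$.
\end{corollary}

\section{Proof of the theorem}\label{sec:proof}

\subsection{Reduction to the five-punctured sphere}

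\begin{proposition}\label{prop:red}
Let $n\ge3$, and let $X$ be as in \S\ref{sss:pinch}. If $\T$ has an admissible realization $\varphi$, then $X$ has one.
\end{proposition}

\begin{proof}
Fix a closed coordinate ball $X_0\subset X$ with center $x_0$. We claim that there is $c>0$ such that
\begin{equation}\label{eq:lower}
\kappa(j(x,\tau);dj(v,s))\ge c\,(|v|+|s|/\im\tau)
\end{equation}
for $x\in X_0$ and $\im\tau$ large. Suppose that this fails with $c=1/k$ at $(x_k,\tau_k)$, where $x_k\to x_*$ and $\im\tau_k\to\infty$. Put
\[
\iota_k(x,w)=j(x,\re\tau_k+w\im\tau_k),\qquad h_k=\beta_{j(x_k,\tau_k)}\circ\iota_k .
\]
The bounded injective maps $h_k$ subconverge to a map $h$ on $X\times\HH$. At $(x_*,i)$ this map vanishes and its differential is singular. By Hurwitz's theorem its Jacobian vanishes identically. So $h$ has a constant value in $\B(1/2)$ on some nonconstant holomorphic disk. For any two points $q,q'$ of this disk, $d_T(\iota_k(q),\iota_k(q'))\to0$. By \eqref{eq:wolpert} and \eqref{eq:pinch}, both $x$ and $\im w$ are then constant on the disk. This contradiction proves the claim.

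Let $\mu,\nu$ denote indices of the coordinates on $X_0$. By \eqref{eq:lower} and Corollary \ref{cor:gamma}, the map $\varphi\circ j$ satisfies $|\Gamma^\tau_{\mu\nu}|\le C\im\tau$ for $x\in X_0$ and $\im\tau$ large. Apply Proposition \ref{prop:cpt} to $j_k(x,w)=j(x,kw)$ at $p=(x_0,i)$, with $\varphi_k$ a suitable affine image of $\varphi$. We get an injective holomorphic map $\psi\colon X\times\HH\to\C^n$ such that
\[
|\Gamma^w_{\mu\nu}(x,w)|\le C\im w\qquad(x\in X_0,\ w\in\HH).
\]
By the reflection principle, $\Gamma^w_{\mu\nu}=0$. Thus the tangent hyperplane of $\psi(X_0\times\{i\})$ is constant. By analytic continuation, $\psi$ maps $Y=X\times\{i\}$ onto an open subset of a hyperplane. Finally, \eqref{eq:wolpert} and \eqref{eq:pinch} give
\[
2\delta(x,i)\ge\sup_\alpha|\log\ell_\alpha(x)-\log\ell_\alpha(x_0)|,
\]
which tends to infinity as $x$ leaves the compact subsets of $X$. Proposition \ref{prop:cpt}\,(2) shows that $\psi|_Y$ is admissible.
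\end{proof}

By induction, it suffices to treat $\T=\T_{0,5}$. For the rest of this section we suppose that this space has an admissible realization $\varphi$, and seek a contradiction.

\subsection{Estimates at a cusp}
Let $P=\C-\{0,1\}$, with Kobayashi metric $\rho(b)|db|$. The density $\rho(b)$ is comparable to $1/(|b|\,|\log|b||)$ for $|b|\le1/e$ and for $|b|\ge e$, and it behaves in the same way at $1$ as at $0$. Placing the punctures at $0,1,\infty,a,1/b$, we view $\T$ as the universal covering space
\[
\pi\colon\T\to M=\{(a,b)\in P^2:ab\ne1\}.
\]
By the Schwarz lemma,
\begin{equation}\label{eq:schwarz}
\kappa\ge\max\{\rho(a)|da|,\ \rho(b)|db|\}.
\end{equation}
Let $\sigma\colon\HH^2\to\T$ be a lift of $(\tau_1,\tau_2)\mapsto(e^{i\tau_1},e^{i\tau_2})$. It is injective, because a loop about $0$ has infinite order in $\pi_1(P)$. It intertwines the translations in $2\pi\mathbb Z^2$ with deck transformations. We write $y_\mu=\im\tau_\mu$.

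\begin{lemma}\label{lem:decay}
For $y_1,y_2\ge2$, the map $\varphi\circ\sigma$ satisfies
\[
|\Gamma^\lambda_{\mu\nu}|\le C\frac{y_\lambda}{y_\mu y_\nu},\qquad|\Gamma^2_{11}|\le Ce^{-y_1/2},\qquad|\Gamma^1_{22}|\le Ce^{-y_2/2}.
\]
\end{lemma}

\begin{proof}
The first estimate follows from \eqref{eq:schwarz} and Corollary \ref{cor:gamma}. By symmetry it remains to prove the second.

The pair $(\tau_1,b)$, where $\tau_1$ is any branch of $-i\log a$, is a local coordinate system at each point of $\T$. The coefficient $\Theta=\Gamma^b_{\tau_1\tau_1}$ of $\varphi$ is a well-defined holomorphic function on $\T$, and $\Theta\circ\sigma=ib\,\Gamma^2_{11}$. Fix $\tau_1$ with $y_1\ge2$, and put $a=e^{i\tau_1}$ and $r=e^{y_1/2}$.

Let $b\in P$ with $|b|<r$, and let $\varpi\colon\D\to P$ be a universal covering with $\varpi(0)=b$. The distance in $P$ between the circles of radii $r$ and $r^{3/2}$ is bounded below by an absolute constant. Hence $|\varpi(\zeta)|<r^{3/2}$ for $|\zeta|<\epsilon$, where $\epsilon$ is absolute. So $(\tau,\zeta)\mapsto(e^{i\tau},\varpi(\zeta))$ maps the bidisk $\{|\tau-\tau_1|<y_1/4,\ |\zeta|<\epsilon\}$ into $M$. By \eqref{eq:schwarz}, Corollary \ref{cor:gamma} applies to each lift of this map. Since $|\varpi'(0)|=1/\rho(b)$, we obtain
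\[
v(b):=\frac{\sup\{|\Theta(x)|:\pi(x)=(a,b)\}}{|b(1-b)|}\le\frac{C}{y_1^2\,\rho(b)\,|b(1-b)|}.
\]

Locally, $v$ is the supremum of the moduli of a bounded family of holomorphic functions. Hence $\log v$ is subharmonic, or identically $-\infty$, on $P\cap\{|b|<r\}$. At $0$ and $1$, the function $v$ grows at most logarithmically, so these singularities of $\log v$ are removable. The upper limit of $v$ at $|b|=r$ is $O(1/r)$. By the maximum principle $v=O(1/r)$ everywhere. For $|b|<1$ this gives $|\Gamma^2_{11}|\le|1-b|\,v(b)=O(e^{-y_1/2})$.
\end{proof}

\subsection{Separation of variables}\label{ss:sep}
A \emph{cusp chart} is a map $\Psi=\varphi\circ\sigma\circ\chi\colon\HH^2\to\C^2$, where $\varphi$ is any admissible realization and $\chi\colon\HH^2\to\{y_1,y_2\ge2\}$ is holomorphic, with $\chi-\mathrm{id}$ bounded and $\|d\chi-I\|\le1/2$. Cusp charts are injective. We write $\eta=(\eta_1,\eta_2)$ for their variable.

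Let $t_k\in\R^2$, and let $A_k$ be affine automorphisms such that $A_k\Psi(\eta+t_k)$ is normalized at some point. Choose $m_k\in2\pi\mathbb Z^2$ with $t_k-m_k$ bounded, and let $g_k$ be the corresponding deck transformation. Then
\[
A_k\Psi(\eta+t_k)=(A_k\circ\varphi\circ g_k)\circ\sigma\bigl(\chi(\eta+t_k)-m_k\bigr).
\]
The maps $\chi(\eta+t_k)-m_k$ subconverge to a map with the same properties as $\chi$. By Proposition \ref{prop:cpt}, the maps $A_k\circ\varphi\circ g_k$ subconverge to an admissible realization. So the left side subconverges to a cusp chart, which we call a \emph{translation limit} of $\Psi$.

\begin{lemma}\label{lem:straight}
Some cusp chart maps each of the curves $\{\eta_1=\mathrm{const}\}$ and $\{\eta_2=\mathrm{const}\}$ into a line.
\end{lemma}

\begin{proof}
The map $\varphi\circ\sigma$ sends a graph $\tau_2=f(\tau_1)$ into a line exactly when
\begin{equation}\label{eq:ode}
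f''=-\Gamma^2_{11}+(\Gamma^1_{11}-2\Gamma^2_{12})f'+(2\Gamma^1_{12}-\Gamma^2_{22})(f')^2+\Gamma^1_{22}(f')^3 .
\end{equation}
Let $c$ be large. By Lemma \ref{lem:decay}, on $\HH_{c-1}^2$ the first coefficient on the right is $O(e^{-y_1/2})$ and the other three are $O(1/c)$. By Cauchy's estimate, their $\tau_2$-derivatives obey the same bounds.

Consider the Banach space of holomorphic functions $q(\tau_1,\eta_2)$ on $\HH_c^2$ with norm $\sup e^{y_1/4}|q|$. Integrating twice in $\tau_1$ along vertical rays from infinity, we get $h$ with $h''=q$ and $|h|,|h'|\le16\|q\|e^{-y_1/4}$. Substitute $f=\eta_2+h$ in the right side of \eqref{eq:ode}. This defines an operator on the closed unit ball of our space, whose values and Lipschitz constant are $O(1/c)$. It therefore has a fixed point.

We obtain a holomorphic function $h_2=O(e^{-c/4})$ on $\HH_c^2$ such that each graph $\tau_2=\eta_2+h_2(\tau_1,\eta_2)$ is mapped into a line. Interchanging the variables, we obtain graphs $\tau_1=\eta_1+h_1(\eta_1,\tau_2)$ with the same property. For $\eta\in\HH_{c+2}^2$, the contraction principle shows that these two equations have a unique common solution $\tau=\chi_0(\eta)$ within distance $1$ of $\eta$. It is holomorphic in $\eta$, and $\chi_0-\mathrm{id}=O(e^{-c/4})$. The map $\chi(\eta)=\chi_0(\eta+i(c+3,c+3))$ gives the required chart.
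\end{proof}

\begin{lemma}\label{lem:split}
Some cusp chart has the form $\Psi(\eta)=(u_1(\eta_1),u_2(\eta_2))$.
\end{lemma}

\begin{proof}
Let $\Psi$ be as in Lemma \ref{lem:straight}. Its coefficients in the variable $\eta$ satisfy $\Gamma^2_{11}=\Gamma^1_{22}=0$. Write
\[
\Psi(\eta)=p(\eta_2)+u(\eta)\,e(\eta_2),\qquad p=\Psi(i,\cdot),\quad e=\partial_1\Psi(i,\cdot).
\]
The scalar function $u$ is univalent in $\eta_1$. The function
\[
\Delta=\det(e,\partial_2\Psi)=\det(e,p')+u\det(e,e')
\]
has no zero, and $\Gamma^2_{12}=\partial_1\Delta/\Delta$. For fixed $\eta_2$, it is either constant or univalent in $\eta_1$. Hence $|\partial_1\Delta/\Delta|\le2/\im\eta_1$ by \eqref{eq:koebe}.

It follows that $\log|\Delta|$ has oscillation $O(\log L)$ on the rectangle $Q_L=[0,L]+i[1,2]$, for integers $L\ge2$. In the univalent case, the integral of $|\partial_1\Delta/\Delta|^2$ over $Q_L$ is the area of $\Delta(Q_L,\eta_2)$ in the cylinder $(\C-\{0\},|dw/w|)$. So this integral is $O(\log L)$, uniformly in $\eta_2$. By symmetry,
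\[
\int_{Q_L\times Q_L}\bigl(|\Gamma^1_{12}|^2+|\Gamma^2_{12}|^2\bigr)=O(L\log L).
\]
The domain of integration consists of $L^2$ real translates of $Q_1\times Q_1$. On one of them the integral is $O(L^{-1}\log L)$. Letting $L\to\infty$, we get a translation limit for which $\Gamma^1_{12}$, $\Gamma^2_{12}$, $\Gamma^2_{11}$ and $\Gamma^1_{22}$ all vanish identically. It has the required form after an affine change of coordinates in $\C^2$.
\end{proof}

\subsection{A realization containing a tube}

\begin{lemma}\label{lem:half}
Let $u$ be univalent on $\HH$. There are $t_k\in\R$ such that the functions
\[
u_k(\eta)=\frac{u(\eta+t_k)-u(i+t_k)}{u'(i+t_k)}
\]
converge to a univalent function $\hat u$ on $\HH$ with $\hat u(\HH_1)\supset\HH$.
\end{lemma}

\begin{proof}
Fix $Y>1$. For $t\in\R$, take the largest disk in $u(\HH_1)$ centered at $u(t+iY)$, and a radius of it which ends on $\partial u(\HH_1)$. We claim that, for some $t$, the preimage of this radius has a finite endpoint. Otherwise the facts in \S\ref{ss:univ}, applied on $\HH_1$, give
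\[
\int_Y^\infty|u'(t+iy)|\,dy\le2K_0Y|u'(t+iY)|\qquad(t\in\R).
\]
Then the mean of $|u'(t+iy)/u'(t+iY)|$ over $0\le t\le L$, $Y\le y\le(4K_0+1)Y$ is at most $1/2$. On the other hand, \eqref{eq:koebe} and a deformation of the path give $\int_0^L(u''/u')(t+iy)\,dt=O(\log L)$ for these $y$. Integrating in $y$, we see that the mean of $\log|u'(t+iy)/u'(t+iY)|$ tends to $0$ as $L\to\infty$. This contradicts Jensen's inequality, and the claim follows.

Take $Y=k+1$. We obtain a disk in $u(\HH_1)$, say of radius $r_k$, with a point $u(t_k+i)$ on its boundary. The function $\im u^{-1}-1$ is positive and harmonic on this disk. It equals $k$ at the center and vanishes at $u(t_k+i)$. Harnack's inequality along the radius gives $r_k\ge k|u'(t_k+i)|/2$.

So $u_k(\HH_1)$ contains a disk of radius at least $k/2$ with $0$ on its boundary. This disk misses $u_k(\HH-\HH_1)$, and $u_k(i)=0$, $u_k'(i)=1$. Hence it is tangent to $\R$ from above, and these disks exhaust $\HH$. The lemma follows from the compactness of normalized univalent functions and the Carath\'eodory kernel theorem.
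\end{proof}

We apply this lemma to the two components of the chart in Lemma \ref{lem:split}. We get a cusp chart $\Psi=\varphi\circ\sigma\circ\chi=(u_1,u_2)$ with $u_\mu(\HH_1)\supset\HH$ for $\mu=1,2$. We fix it, and put $\Omega=\varphi(\T)$. Then $\Omega\supset\HH^2$.

\begin{lemma}\label{lem:trans}
For every sequence $s_k\in\R^2$ there are deck transformations $g_k$ such that $\varphi\circ g_k-s_k$ subconverges to an admissible realization whose image meets $\HH^2$.
\end{lemma}

\begin{proof}
Suppose that all lines disjoint from $\Omega$ are parallel to the axes. These lines cover $\partial\Omega$, so $\Omega$ is a component of a product of two open plane sets. Being simply connected and hyperbolic, $\Omega$ is then biholomorphic to the bidisk. This is impossible, as $\T$ has only countably many automorphisms.

Hence some line $z_1=c-\lambda z_2$ with $\lambda\ne0$ is disjoint from $\Omega$. Since $u_1(\HH)\times\HH\subset\Omega$, the set $u_1(\HH)$ misses the half-plane $c-\lambda\HH$. This half-plane is thus disjoint from $\HH$, and so $\im u_1$ is bounded below. On the line $\im\eta_1=1$ we have $\im u_1\le0$, because $u_1$ is injective and $u_1(\HH_1)\supset\HH$. The same holds for $u_2$. The Herglotz representation on $\HH_1$ now gives
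\[
\im u_\mu(\eta_\mu)=\alpha_\mu\im\eta_\mu+O(1),
\]
where $\alpha_\mu>0$ since $u_\mu(\HH_1)\supset\HH$. By the gradient estimate for bounded harmonic functions, we can fix $Y$ such that $|u_\mu'-\alpha_\mu|\le\alpha_\mu/2$ and $\im u_\mu\ge1$ on the line $\im\eta_\mu=Y$.

Put $p=(iY,iY)$. There are $t_k\in\R^2$ with $\re\Psi(p+t_k)=s_k$. The maps $\Psi(\eta+t_k)-s_k$ are normalized at $p$, and their values at $p$ stay in a compact subset of $\HH^2$. The construction of translation limits in \S\ref{ss:sep} gives the assertion.
\end{proof}

\subsection{Drift of the supporting lines}
We consider closed sets $K$ of lines in the projective plane $\mathbb P^2\supset\C^2$. They form a compact metric space under the Hausdorff metric, on which $\R^2$ acts by translations. Let $|K|$ be the set of points of $\C^2$ lying on lines of $K$; it is closed.

Let $\KK$ be the closure of the $\R^2$-orbit of the set of all lines disjoint from $\Omega$. For $K\in\KK$, the set $|K|$ misses $\HH^2$. Let $\Omega_K$ be the component of $\C^2-|K|$ containing $\HH^2$. Then
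\begin{equation}\label{eq:all}
\Omega_K\text{ is biholomorphic to }\T\text{ for every }K\in\KK .
\end{equation}
Indeed, write $K$ as a limit of translates by vectors $-s_k$, and take the limit realization in Lemma \ref{lem:trans}. By Proposition \ref{prop:cpt}, its image misses $|K|$ and has its boundary in $|K|$. Since the image meets $\HH^2$, it is $\Omega_K$.

The projection $\im\colon\C^2\to\R^2$ maps a complex line onto $\R^2$ unless the line has a real direction vector. Hence every affine line of $K$ has a real direction vector, and projects onto a real line with that direction.

Fix a minimal nonempty closed invariant subset $\KK_0\subset\KK$. The closure $Z$ of $\im|K|$ is unchanged by real translations, and can only decrease in a limit of translates. By minimality, $Z$ is the same for all $K\in\KK_0$. It is nonempty by \eqref{eq:all}. Let $B$ be the component of $\R^2-Z$ containing the positive quadrant. It is a convex domain, and $\R^2+iB\subset\Omega_K$ for all $K\in\KK_0$.

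Let $y\in\partial B$ be a point where $B$ has a unique supporting real line. Let $v\in\R^2$ be a unit tangent vector and $e\in\R^2$ the inner unit normal at $y$. Put $\ell=iy+\C v$. Since $y\in Z$, there is a limit of translates $K\in\KK_0$ which contains a line through $iy$. The projection of this line misses $B$, so the line is $\ell$.

\begin{lemma}\label{lem:nocyl}
If $\ell\in K\in\KK_0$, then every neighborhood of $iy$ meets a line of $K$ which is not parallel to $\ell$.
\end{lemma}

\begin{proof}
Use the coordinates $(\zeta,\omega)\mapsto iy+\zeta e+\omega v$. Suppose that all lines of $K$ which meet the bidisk $r\D\times r\D$ are parallel to $\ell$. We may take $r$ so small that $y+se\in B$ for $0<s<r$. In the bidisk we have $|K|=E\times r\D$, where $E$ is relatively closed in $r\D$, contains $0$, and misses the upper half of $r\D$. Let $U$ be the component of $r\D-E$ containing this half-disk. Then $U\times r\D\subset\Omega_K$.

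For $\zeta_0\in E$, the function $\zeta-\zeta_0$ has no zero on the simply connected domain $\Omega_K$. So no loop in $U$ winds around a point of $E$, and $U$ is simply connected. Let $F\colon\D\to U$ be a Riemann map. It has no zero, so it is outer. Since $|F(0)|<r$, its radial limits have modulus less than $r$ on a set of positive measure. These limits belong to $E$.

Consider the distinct holomorphic disks $f_1=(F,0)$ and $f_2=(F,r/2)$ in $\Omega_K$. Their pointwise Kobayashi distance is bounded, because $U\times r\D\subset\Omega_K$. Along a set of radii of positive measure, $f_1$ converges to points of $|K|$. In view of \eqref{eq:all}, this contradicts Theorem \ref{thm:disks}.
\end{proof}

\begin{lemma}\label{lem:fill}
For every $K\in\KK_0$ we have $\R^2+iy\subset|K|$.
\end{lemma}

\begin{proof}
Put $A(K)=\{d\in\R:\ell+de\in K\}$. We claim that if $K\in\KK_0$, $0\in A(K)$ and $d\in\R$, then some $K'\in\KK_0$ satisfies $A(K')\supset A(K)\cup\{d\}$.

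By Lemma \ref{lem:nocyl}, $K$ contains lines $p_k+\C v_k$, where $p_k\to iy$ and the $v_k\ne\pm v$ are real unit vectors. Their projections miss $B$. Since the supporting line at $y$ is unique, we may assume that $v_k\to v$. As $v_k$ is not parallel to $v$, there is $t_k\in\R$ with $t_kv+de\in\R v_k$. Translate $K$ by $-t_kv$. Each line parallel to $\ell$ is preserved, while $p_k+\C v_k$ becomes $p_k+de+\C v_k$, which converges to $\ell+de$. Any limit $K'$ of these translates is as claimed.

By induction, every finite subset of $\R$ lies in $A(K)$ for some $K\in\KK_0$. By compactness, $A(K)=\R$ for some $K\in\KK_0$, and then $\R^2+iy\subset|K|$. The last condition is closed and invariant under real translations. By minimality it holds on all of $\KK_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $K\in\KK_0$. The points with a unique supporting real line are dense in $\partial B$, so Lemma \ref{lem:fill} gives $\R^2+i\,\partial B\subset|K|$. Therefore $\Omega_K=\R^2+iB$, and all real translations are automorphisms of $\Omega_K$. By \eqref{eq:all}, $\T_{0,5}$ has uncountably many automorphisms, which is false. Hence $\T_{0,5}$ has no admissible realization, and the theorem follows from Proposition \ref{prop:red}.
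\end{proof}

\section{Exhaustions and peak points}\label{sec:local}

We return to an arbitrary Teichm\"uller space $\T$ of dimension $n\ge2$.

\subsection{}
Proposition \ref{prop:cpt} does not require the maps to be defined on all of $\T$. This yields a stronger form of the theorem.

\begin{corollary}[Compact obstruction]\label{cor:compact}
There is a closed $d_T$-ball $\Sigma\subset\T$ such that no domain $G$ with $\Sigma\subset G\subset\T$ is biholomorphic to a weakly linearly convex domain. In particular, $\T$ is not an increasing union of domains biholomorphic to weakly linearly convex domains.
\end{corollary}

\begin{proof}
Otherwise there are admissible maps whose domains contain larger and larger balls about a fixed point. After affine normalization they subconverge to an admissible realization, contrary to Theorem \ref{thm:main}.
\end{proof}

\subsection{}
A boundary point $p$ of a bounded domain $\Omega$ is a \emph{peak point} if some function $h$, holomorphic on $\Omega$ and continuous on $\overline\Omega$, satisfies $h(p)=1$ and $|h|<1$ elsewhere. For example, a point of $\overline\Omega$ farthest from the origin is a peak point. Local convexity at peak points was excluded in \cite{PW}. To localize our theorem, we use the recurrence argument of Gupta and Seshadri \cite{GS}.

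\begin{corollary}[Peak points]
Let $\Omega\subset\C^n$ be a bounded domain biholomorphic to $\T$, and let $U$ be an open neighborhood of a peak point $p$. Then some component of $\Omega\cap U$ is not biholomorphic to a weakly linearly convex domain.
\end{corollary}

\begin{proof}
Identify $\Omega$ with $\T$, and fix $x_0\in\Omega$. The Teichm\"uller geodesic flow is ergodic (\cite{Masur}, \cite{Veech}). By Fubini's theorem, almost every $x\in\Omega$ is the center of a Teichm\"uller disk almost all of whose radii accumulate at every point of the moduli space. The radial limits of $h$ on this disk have modulus at least $|h(x)|$ on a set of positive measure. Since $h$ is Lipschitz for $d_T$, the supremum of $|h|$ on the orbit of $x_0$ is at least $|h(x)|$.

Letting $x\to p$, we find automorphisms $g_k$ with $|h(g_k(x_0))|\to1$. By the maximum principle, $|h\circ g_k|\to1$ locally uniformly, and hence $g_k\to p$ locally uniformly. For large $k$, the connected set $g_k(\Sigma)$ lies in a component of $\Omega\cap U$. Corollary \ref{cor:compact} applies to the preimage of this component under $g_k$.
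\end{proof}

\end{document}
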